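\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cs}{\mathfrak{s}}

\begin{document}
\title[Positive product formulas]{Positive product formulas for the Bessel functions of the symmetric groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Bessel functions associated with the symmetric group $S_N$ depend on a parameter $\kappa>0$ and are conjectured to satisfy a product formula with probability measures. Equivalently, the addition of spectra of random matrices should extend to each $\beta=2\kappa$. For $\kappa=\frac12,1,2$ the formula comes from real, complex and quaternionic matrices. In this paper it is proven for $\kappa=\frac13,\frac14,\frac16$, for every $N$ and all arguments. The sum of two random matrices is replaced by a random hyperbolic plane curve of degree $N$. The density of the curve is built from its discriminant and from the Siegel theta series of the root lattice $E_6$, $E_7$ or $E_8$, respectively. This density is shown to be positive and to satisfy a first order differential equation, which remains valid across the singular curves. The product formula is deduced from that equation.
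\end{abstract}
\maketitle

\section{Introduction}

Let $X$ and $Y$ be independent random self-adjoint $N\times N$ matrices, uniformly distributed among those with spectra $a,b\in\R^N$. The Laplace transform of $X$ is a Bessel function $J_\kappa(a,\cdot)$, where $\kappa=\frac12,1,2$ for real, complex or quaternionic entries. Thus the law $\mu_{a,b}$ of the spectrum of $X+Y$ satisfies
\begin{equation}
J_\kappa(a,y)J_\kappa(b,y)=\int J_\kappa(x,y)\,d\mu_{a,b}(x),\qquad y\in\mathbb{C}^N. \label{prod}
\end{equation}
The function $J_\kappa$ is defined for every $\kappa>0$. Is there still a probability measure satisfying (\ref{prod}) when there are no matrices? This is conjectured; see R\"osler \cite{R} and Gorin and Marcus \cite[Conjecture 2.1]{GM}. We prove it for three values of $\kappa$.

\begin{theorem}\label{main}
Let $\kappa\in\{\frac13,\frac14,\frac16\}$. For each $N$ and all $a,b\in\R^N$ there is a probability measure $\mu_{a,b}$ satisfying (\ref{prod}). It is supported by the set of spectra of sums of real symmetric matrices with spectra $a$ and $b$.
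\end{theorem}

The case $N\le2$ is classical. The conjecture would follow from Stanley's conjecture on products of Jack polynomials \cite{St}, and the Pieri rule settles it when $b$ has a single nonzero coordinate \cite{Am}. R\"osler \cite{R} proved a radial version. Biane, Bougerol and O'Connell \cite{BBO} treated $\kappa=1$ for all Coxeter groups, and Mergny \cite{Me} proved positivity in the limit $N\to\infty$ with $N\kappa$ fixed. We know of no published proof of (\ref{prod}) for all $N,a,b$ at any positive $\kappa$ other than $\frac12,1,2$. The conjecture for general $\kappa$ is not settled here.

The spectra of $X$, $Y$ and $X+Y$ can all be read from the curve $\det(z-X-tY)=0$, a fact used by Speyer \cite{Sp} for Horn's problem. We put a measure directly on these curves. Throughout, $L$ is one of the root lattices $E_6,E_7,E_8$, its rank is $c$, and
\[
\kappa=\frac{10-c}{12}.
\]
In genus one the theta series of these lattices satisfy the differential equation of Mathur, Mukhi and Sen \cite{MMS} and of Kaneko and Zagier \cite{KZ}. Section 2 proves an analogue for plane curves of any degree. Section 3 shows that the theta series is positive on hyperbolic curves. Sections 4 and 5 show that singular curves contribute no boundary terms, first for nodes and then in general. Theorem \ref{main} is deduced in Section 6.

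The Dunkl operators are $T_i=\partial_i+\kappa\sum_{j\ne i}(a_i-a_j)^{-1}(1-(i,j))$, and $\Delta_\kappa=\sum T_i^2$. We need the following facts, for which see \cite{RV}. If $s$ is a homogeneous symmetric polynomial then $s(T)$ acts on symmetric functions as a differential operator with principal symbol $s$, and $s(T)J_\kappa(\cdot,y)=s(y)J_\kappa(\cdot,y)$. The pairing $(s(T)h)(0)$ on symmetric polynomials is nondegenerate, and $(J_\kappa(b,T)h)(0)=h(b)$. The Dunkl transform is an automorphism of the Schwartz space which carries $\Delta_\kappa$ to multiplication by $-|y|^2$.

Fix $N\ge3$ and $Y=\mathrm{diag}(b)$ with distinct real $b_i$. Let $V$ and $P$ be the spaces of polynomials in $(z,t)$ of degree at most $N-1$ and $N-3$, and let
\[
\mathcal{A}=\prod_{i=1}^N(z-b_it)+V,\qquad \pi(X)=\det(z-X-tY)\in\mathcal{A}.
\]
Each $f\in\mathcal A$ defines a reduced projective curve $\Sigma$, smooth at infinity. The discriminant $D(f)$ is the product of the critical values of $f$; it is an irreducible polynomial. With $\omega=dt/f_z$, the map $\psi\mapsto\psi\omega$ identifies $P$ with $H^0(K_\Sigma)$ and $V$ with $H^0(K_\Sigma(2))$, where $K_\Sigma$ is the dualizing sheaf.

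Suppose $D(f)\ne0$, so that $\Sigma$ has genus $g=\binom{N-1}2$. A \emph{marking} is a symplectic basis $A_i,A_i'$ of $H_1(\Sigma,\mathbb Z)$. It determines normalized differentials $v_i=\varphi_i\omega$, a period matrix $\tau$, a prime form $E$, and the symmetric bidifferential $B(p,q)$ which has biresidue $1$ on the diagonal and zero $A$-periods \cite{F}. Let $\Lambda$ be the determinant of the $A$-periods of the monomial basis of $P$. Under the scaling $f\mapsto s^Nf(z/s,t/s)$ the volume form $df$, $D$ and $\Lambda$ have the respective weights
\begin{equation}
\binom{N+2}3,\qquad N(N-1)^2,\qquad -\binom N3. \label{wts}
\end{equation}

An element $\Gamma\in\Sym^2V$ is a polynomial $\Gamma(p,q)$ in two points of the plane. It is also a bilinear form on the covectors of $\mathcal A$. For a field $\Gamma=(\Gamma^{ij})$ and a one-form $\eta$ on $\mathcal A$ put $(\dv\Gamma)^j=\sum_i\partial_i\Gamma^{ij}$, $\Gamma(\eta)^j=\sum_i\Gamma^{ij}\eta_i$ and $\Gamma:\nabla\eta=\sum\Gamma^{ij}\partial_i\eta_j$. Define $\Gamma_B\in\Sym^2V$ by
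\[
\Gamma_B(p,q)\,\omega(p)\omega(q)=(t_p-t_q)^2B(p,q).
\]

A real $f\in\mathcal A$ is \emph{hyperbolic} if $f(\cdot,t)$ has real roots $x_1(t)\le\dots\le x_N(t)$ for all real $t$. By the theorem of Helton and Vinnikov \cite{HV} this means that $f=\pi(X)$ with $X$ real symmetric. By Rellich's theorem the branches at a real point are then graphs of real analytic functions of $t$. Let $\Omega$ be the open set of hyperbolic $f$ with $D(f)\neq0$. For $f\in\Omega$ the curve $\Sigma$ is the double of the bordered surface $\Sigma_+=\{\im t>0\}$. The classes which change sign under complex conjugation form a Lagrangian summand of $H_1(\Sigma,\mathbb Z)$. A marking is called \emph{real} if the $A_i$ span this summand.

\section{Theta series}

Let $F(u)$, $u\in\mathbb C^g$, be a theta function of the second order for $\tau$. Write $F_0$, $F_{ij}$, $F_{ijkl}$ for its value and derivatives at $u=0$, and set
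\[
W_{ij}=(t_p-t_q)^2\varphi_i(p)\varphi_j(q),\qquad G(F)=F_0\Gamma_B+\tfrac12\sum F_{ij}W_{ij}.
\]
The functions $\theta(e+u)\theta(e-u)$ span the theta functions of the second order. Hence Fay's identity \cite[Corollary 2.12]{F} gives
\begin{equation}
\frac{F(\int_q^pv)}{E(p,q)^2}=\frac{G(F)(p,q)\,\omega(p)\omega(q)}{(t_p-t_q)^2}. \label{fay}
\end{equation}

\begin{definition}
Let $R$ be the set of roots of $L$, of squared length $2$. The second order theta function $F^L$ is
\[
F^L(u)=\frac1{\#R}\sum_{\alpha\in R}\ \sum_{\ell\in L^g}\exp\Big(\pi\mathrm i\sum_{i,j}\tau_{ij}\langle\ell_i,\ell_j\rangle+2\pi\mathrm i\sum_i\langle\ell_i,\alpha\rangle u_i\Big).
\]
Also let $w_c=D^{-(c+2)/12}\Lambda^{-c/2}=D^{\kappa-1}\Lambda^{-c/2}$.
\end{definition}

Thus $F^L_0$ is the Siegel theta series of $L$. The aim of this section is the following.

\begin{theorem}\label{pde}
On $\{D\ne0\}$, for any marking, $\dv(w_cG(F^L))=-\kappa\,w_cF_0^L\,f_{zz}$.
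\end{theorem}

The proof is a linear extrapolation in $c$ from Hermitian matrices, which correspond to $c=-2$, and symmetric matrices, which correspond to $c=4$.

We recall some results of Beauville \cite{B2,B3}. Over $\{D\ne0\}$ the map $\pi$ on complex matrices is smooth. The group of diagonal matrices modulo scalars acts freely on each fiber, and the quotient is the set of line bundles $\mathcal M$ of degree $g-1$ without sections, that is, the set $\{\theta(e)\ne0\}$ in the Jacobian. Transposition acts by $e\mapsto-e$. So the symmetric matrices form an \'etale cover whose fibers, up to conjugation by signs, consist of the characteristics $m$ with $\theta[m](0)\ne0$.

The form $\tr X^2$ induces on the covectors of $\mathcal A$ the form
\[
\Gamma_X(p,q)=\tr\big(\adj(z_p-X-t_pY)\adj(z_q-X-t_qY)\big).
\]
On $\Sigma$ we have $\adj(z-X-tY)\,\omega=rl$ with right and left eigenvectors $r,l$. The quotient $l(q)r(p)/(t_p-t_q)$ has only a simple pole on the diagonal, so it is the Szeg\H{o} kernel of $\mathcal M$. By (\ref{fay})
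\begin{equation}
\Gamma_X=\Gamma_B+\sum(\partial_i\partial_j\log\theta)(e)\,W_{ij}. \label{gx}
\end{equation}
Direct differentiation shows that the Laplacian of the $V$-valued function $\pi$ is $-f_{zz}$ on all matrices and $-\frac12f_{zz}$ on symmetric matrices.

\begin{lemma}\label{herm}
For $f\in\Omega$ and a real marking, $\Gamma_B$ is an average of the $\Gamma_X$ with $X$ Hermitian and $\pi(X)=f$. For every marking and every constant symmetric matrix $C$,
\begin{equation}
\dv(\Lambda\Gamma_B)=-\Lambda f_{zz},\qquad 2\pi\mathrm i\dv\Big(\Lambda\sum C_{ij}W_{ij}\Big)=\Lambda\,\Gamma_B\Big(\sum C_{ij}d\tau_{ij}\Big). \label{two}
\end{equation}
\end{lemma}

\begin{proof}
On the quotient by the diagonal group, both $dX$ and $\Lambda\,de\,df$ give algebraic volume forms without zeros over $\{D\ne0\}$. Their ratio is constant on fibers because the theta divisor is irreducible. Hence it is a multiple of a power of $D$. By (\ref{wts}) its weight is zero, so it is constant.

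The Hermitian matrices over $f\in\Omega$ map onto a compact open subset of $\{\mathcal M:\mathcal M\otimes\overline{\mathcal M}=K_\Sigma\}$. For a real marking the components of this set are translates of $\R^g/\mathbb Z^g$. On such a torus $\partial_i\partial_j\log\theta$ has mean zero, so (\ref{gx}) proves the first assertion. Also the image of Lebesgue measure is locally a constant multiple of $|\Lambda|\,df$. If $\eta$ has compact support in $\Omega$ then $\Gamma_X:\nabla\eta-\eta(f_{zz})$ is the divergence of $\pi^*\eta$ and has integral zero. This proves the first identity for real markings.

The identity continues analytically in $(b,f)$, and the monodromy group of smooth plane curves has finite index in $Sp_{2g}(\mathbb Z)$ \cite{B1}. Both $\Lambda$ and $\Lambda B$ are polynomials in the cycles $A_1,\dots,A_g$. By Zariski density the identity holds for all complex Lagrangian frames. Replacing $A_i$ by $A_i+\varepsilon\sum C_{ij}A_j'$ changes $\Lambda$ to $\Lambda(1+\varepsilon\tr C\tau)$ and $B$ to $B-2\pi\mathrm i\varepsilon\sum C_{ij}v_iv_j$, to first order. The coefficient of $\varepsilon$ gives the second identity.
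\end{proof}

\begin{lemma}\label{symm}
The Jacobian $\mathcal J$ of $\pi$ on symmetric matrices satisfies $\mathcal J^{-1}=\mathrm{const}\cdot w_4\,\theta[m](0)^4$.
\end{lemma}

\begin{proof}
The set $\{D\circ\pi=0\}$ is the union of two hypersurfaces. On the first, $Z_1$, some $z-X-tY$ has corank at least two. On the second, $Z_2$, it has a null vector $r$ with $r^Tr=r^TYr=0$. The incidence varieties show that $Z_1$ and $Z_2$ are irreducible, except that for $N=3$ the components of $Z_2$ are permuted transitively by the sign changes. The functions $\theta[m](0)^8\Lambda^{-4}$ and $D/\mathcal J^2$ are invariant under sign changes, and are regular and nonzero off $Z_1\cup Z_2$. Since $\mathcal J$ has weight $\binom{N+1}3$, both have weight $4\binom N3$. So it suffices to show that both have order zero along $Z_1$.

We work near a general diagonal matrix, whose curve consists of $N$ lines. Let $\delta_{ij}$ be the critical value of $f$ near the intersection of the lines $i$ and $j$. Taking Schur complements shows that $\delta_{ij}=y_{ij}^2$, where the $y_{ij}$ and the diagonal entries are local coordinates for $X$. Hence $D/\mathcal J^2$ is a unit. Choose the $A_i$ in the span of the vanishing cycles. Then $\Lambda$ is a unit and $\im\tau\to\infty$. A loop around $\delta_{ij}=0$ changes the sign of $y_{ij}$ alone. This is not a conjugation by signs, so the loop moves $m=(m',m'')\in(\mathbb Z/2)^{2g}$. But $\tau\mapsto\tau+nn^T$ moves $m$ only if $n\cdot m'$ is even. Therefore $m'=0$ and $\theta[m](0)\to1$.
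\end{proof}

\begin{proof}[Proof of Theorem \ref{pde}]
Write $dH=\sum_{k,l}(\partial_{kl}H)\,d\tau_{kl}$ for functions of $\tau$. Consider the conditions
\begin{equation}
\partial_{kl}F_0=\frac c{8\pi\mathrm i}F_{kl},\qquad
\frac13\big(\partial_{kl}F_{ij}+\partial_{il}F_{kj}+\partial_{ik}F_{lj}\big)=\frac{c+2}{24\pi\mathrm i}F_{ijkl}. \label{heat}
\end{equation}
The only invariants of degree $2$ or $4$ of the Weyl group of $L$ are multiples of powers of the norm. So the averages of $\langle\ell,\alpha\rangle^2$ and $\langle\ell,\alpha\rangle^4$ over $R$ are $2|\ell|^2/c$ and $12|\ell|^4/(c(c+2))$. By polarization $F^L$ satisfies (\ref{heat}) term by term. By the heat equation $F^m(u)=\theta[m](0)^2\theta[m](u)^2$, with $m$ even, satisfies (\ref{heat}) for $c=4$.

Rauch's variational formula shows that for $\psi\in V$ the number $d\tau_{kl}(\psi)$ is a constant times $\sum_{f_z=0}\Res\varphi_k\varphi_l\psi\,\omega^3/(dt\,dz)$. Hence $W_{ij}(d\tau_{kl})$, contracted in the variable $p$, is symmetric in $i,k,l$. Now fix $f$. For any number $c$ and any second order theta function $F$ at $f$, define
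\begin{align*}
\mathcal E_c(F)={}&w_c^{-1}\Big(F_0\dv(w_c\Gamma_B)+\tfrac12\sum F_{ij}\dv(w_cW_{ij})\Big)+\frac{10-c}{12}F_0f_{zz}\\
&+\frac c{8\pi\mathrm i}\sum F_{kl}\Gamma_B(d\tau_{kl})+\frac{c+2}{48\pi\mathrm i}\sum F_{ijkl}W_{ij}(d\tau_{kl}).
\end{align*}
For a family $F$ satisfying (\ref{heat}), the product rule shows that the asserted equation is equivalent to $\mathcal E_c(F)=0$. The expression $\mathcal E_c(F)$ is linear in $F$ and affine in $c$.

By (\ref{two}), $\mathcal E_{-2}=0$. Writing the Laplacian on symmetric matrices in the coordinates $f$ gives $\dv(\Gamma_X/\mathcal J)=-\frac12f_{zz}/\mathcal J$. By (\ref{gx}) and Lemma \ref{symm} this says that $\mathcal E_4(F^m)=0$.

It remains to see that the $F^m$ span the second order theta functions for general $(b,f)$. Let $\Theta(u)$ be the standard basis of that space, written as a column. The addition formula has the form $\theta[m](u)^2=\Theta(u)^TQ_m\Theta(0)$, where the $Q_m$ with $m$ even are invertible and form an orthogonal basis of the symmetric matrices. On a general plane curve at most one even theta constant vanishes, and none if $N\le5$ \cite[Theorem 2.1]{PSV}. If a vector $w$ is orthogonal to $Q_m\Theta(0)$ for all the other $m$, then $w\Theta(0)^T+\Theta(0)w^T$ is zero or has rank $2^g>2$. Hence $w=0$. Thus $\mathcal E_4=0$, and so $\mathcal E_c=0$ for all $c$. By continuity this holds for all $(b,f)$.
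\end{proof}

\section{Positivity}

In this section $f\in\Omega$, the marking is real and $F=F^L$. Because $L$ is even, the quantities defined below do not depend on the choice of real marking. For a smooth function $h$ on the closure of $\Sigma_+$ let $\|dh\|$ be the $L^2$-norm, and let $y_h$ be the functional $\psi\mapsto\int_{\partial\Sigma_+}h\psi\omega$ on $P$. The next proof represents a theta series by Weyl operators, a device from the theory of quantum theta functions \cite{Ma}.

\begin{proposition}\label{pos}
We have $F_0>0$. Let $M=\sum F_{ij}\,\varphi_i\otimes\varphi_j/(2F_0)$, a real element of $\Sym^2P$. Then
\begin{gather}
\Big|F\Big(\int_{\partial\Sigma_+}hv\Big)\Big|\le F_0\,e^{\pi\|dh\|^2},\qquad M(y_h,y_h)\le\pi\|dh\|^2\qquad(h\text{ real}), \label{real}\\
M(y_h,y_{\bar h})\le2\pi\|\bar\partial h\|^2\qquad(h\text{ complex}). \label{cplx}
\end{gather}
\end{proposition}

\begin{proof}
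Let $C_i\in H_1(\Sigma_+,\mathbb Z)$ be dual to the $A_i$ and put $n_{ij}=C_i\cdot C_j$. The harmonic forms $\xi_i=2\re v_i$ vanish along $\partial\Sigma_+$ and are Lefschetz dual to the $C_i$. Each $A_i'$ differs from $C_i$ by $A$-cycles. Therefore, on $\Sigma_+$,
\[
\langle\xi_i,\xi_j\rangle=2\im\tau_{ij},\qquad \int\xi_i\wedge\xi_j=\pm n_{ij},\qquad 2\re\tau_{ij}\equiv n_{ij}\pmod 2 .
\]
Consider the $L^2$ one-forms on $\Sigma_+$ with values in $L\otimes\R$, with the Hodge star as complex structure. The Weyl operators on the Fock space of this Hilbert space satisfy
\[
\mathcal W(\xi)\mathcal W(\xi')=e^{\pi\mathrm i\int\langle\xi\wedge\xi'\rangle}\mathcal W(\xi+\xi'),
\]
and $\mathcal W(\xi)$ has vacuum expectation $e^{-\pi\|\xi\|^2/2}$. The operators
\[
U_\ell=(-1)^{\sum_{i<j}n_{ij}\langle\ell_i,\ell_j\rangle}\,\mathcal W\Big(\sum\ell_i\xi_i\Big)
\]
form a unitary representation of $L^g$. By Stokes' theorem they commute with each $\mathcal W(\alpha\,dh)$, and $\langle\xi_i,dh\rangle=-2\mathrm i\int_{\partial\Sigma_+}hv_i$. Sum the vacuum expectation of $U_\ell\mathcal W(\alpha\,dh)$ over $\ell$ and average over $\alpha$. The result is
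\[
\chi(h)=e^{-\pi\|dh\|^2}F\Big(\int_{\partial\Sigma_+}hv\Big).
\]
The Fej\'er means of $\sum U_\ell$ are positive operators. Hence the kernel $\chi(h-h')\exp(2\pi\mathrm i\int dh\wedge dh')$ on real functions is positive semidefinite. In particular $|\chi(h)|\le\chi(0)=F_0$. The vectors $\int hv$ fill $\mathrm i\R^g$ and $F\not\equiv0$, so $F_0>0$.

The mixed second derivative of the kernel at $h=h'=0$ is also positive semidefinite. For complex $h$ this says
\[
\pi\|dh\|^2-M(y_h,y_{\bar h})\ge\pi\Big|\int dh\wedge d\bar h\Big|=\pi\big|\|\partial h\|^2-\|\bar\partial h\|^2\big|,
\]
which contains the remaining inequalities.
\end{proof}

\begin{definition}
On $\Omega$ let
\[
\rho=|D|^{\kappa-1}|\Lambda|^{-c/2}F_0,\qquad \Gamma=G(F)/F_0=\Gamma_B+(t_p-t_q)^2M,
\]
and let $\mathcal B(p,q)=\Gamma(p,q)\,\omega(p)\omega(q)/(t_p-t_q)^2$. Set $\rho=0$ at the other real points of $\mathcal A$.
\end{definition}

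The bidifferential $\mathcal B$ is symmetric and its only pole is on the diagonal, with biresidue $1$. Since $D$ and $\mathrm i^g\Lambda$ are real, Theorem \ref{pde} gives
\begin{equation}
\dv(\rho\Gamma)=-\kappa\rho f_{zz} \label{eq}
\end{equation}
on $\Omega$. The function $\rho$ is semialgebraic, because a Siegel modular form evaluated on an algebraic frame of differentials is an algebraic function.

\begin{corollary}\label{refl}
The kernel $\mathcal K(p,q)=-\mathcal B(p,\bar q)$ is positive semidefinite on $\Sigma_+$.
\end{corollary}

\begin{proof}
The Green function of $\Sigma_+$ is odd under conjugation, so its complex differential has zero $A$-periods. Thus $-B(p,\bar q)=\pi k(p,q)$, where $k$ is the Bergman kernel of $\Sigma_+$ (see \cite[Chapter VI]{F}). Given points $p_j$ and numbers $e_j$, solve $\bar\partial h=\sum e_j\overline{k(\cdot,p_j)}$ on the bordered surface. In local coordinates $y_h$ is $2\mathrm i\sum e_j$ times evaluation of $\psi\omega$ at $p_j$, and $\|\bar\partial h\|^2=2\sum e_j\bar e_lk(p_j,p_l)$. Now (\ref{cplx}) is the required inequality.
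\end{proof}

\begin{lemma}\label{bdd}
$\Gamma_B$, $M$ and $\Gamma$ are bounded on bounded subsets of $\Omega$.
\end{lemma}

\begin{proof}
For $\Gamma_B$ this follows from Lemma \ref{herm}. Choose a real interval $I$ so far out that the $N$ sheets of $\Sigma$ are uniformly separated over a complex neighborhood of $I$. A polynomial in $P$ is determined by its values on these sheets. Using functions supported there, we can write each real functional $y$ on $P$ as $y_h$ with $\|dh\|\le C|y|$, uniformly in $f$. By (\ref{real}), $M(y,y)\le C|y|^2$, and $F(\int_q^pv)/F_0$ is bounded when $p,q$ lie on one sheet over $I$. For such points
\[
\frac{(t_p-t_q)^2}{E(p,q)^2\,dt_p\,dt_q}=\exp\int_q^p\!\!\int_q^p\Big(B-\frac{dt\,dt'}{(t-t')^2}\Big)
\]
is bounded because $\Gamma_B$ is. By (\ref{fay}), $(t_p-t_q)^2M(p,q)$ is bounded for these $p,q$.

Suppose $|M|\to\infty$ along a convergent sequence of $f$. Then $M/|M|$ has a nonzero negative semidefinite limit point $M'$. On the limit curve $M'(p,q)=0$ for $p,q$ on one sheet over $I$. So $M'(p,p)=0$, and hence $M'(p,\cdot)=0$, on every sheet. This forces $M'=0$, a contradiction.
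\end{proof}

\section{The nodal case}

Call a real point of $\mathcal A$ \emph{good} if it has a neighborhood on which $\rho$ is integrable and (\ref{eq}) holds in the sense of distributions. All points outside the boundary of $\Omega$ are good.

\begin{proposition}\label{nodal}
A point $f_0\in\overline\Omega$ whose curve has only nodes is good.
\end{proposition}

\begin{proof}
Let $p_j$ be the critical points of $f$ near the nodes and let $\delta_j=f(p_j)$. Nodes impose independent conditions on $V$. So the $\delta_j$ are part of a coordinate system, and $D$ is a unit times $\prod\delta_j$.

Choose a marking for which the span of the $A_i$ contains the vanishing cycles $\gamma_j$. By the transformation law for theta series, the pair $\Lambda^{-c/2}(F^L_0,G(F^L))$ for the real marking is a linear combination, with constant coefficients, of such pairs for the new marking, with $L^g$ replaced by its cosets in $(L^*)^g$. We use the standard degeneration formulas \cite[Chapter III]{F}. In the new marking $\Lambda^{\pm1}$, $\varphi_i$ and $\Gamma_B$ are holomorphic at $f_0$, and so is $\tau-\sum\gamma_j\gamma_j^T\log\delta_j/(2\pi\mathrm i)$. Put $\varphi_\ell=\sum\ell_i\varphi_i$ and $\ell(\gamma_j)=\int_{\gamma_j}\varphi_\ell\omega\in L^*$. The term of $G$ indexed by $\ell$ is a holomorphic function times
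\[
\prod_j\delta_j^{|\ell(\gamma_j)|^2/2}\Big(\Gamma_B-\frac{4\pi^2}c(t_p-t_q)^2\langle\varphi_\ell(p),\varphi_\ell(q)\rangle\Big),
\]
and the series converge to holomorphic functions of roots of the $\delta_j$. In particular $\rho=O(\prod|\delta_j|^{\kappa-1})$, which is integrable.

The covector $d\delta_j$ is evaluation at $p_j$. On $\delta_j=0$ it is proportional to the residue at the node, that is, to the period over $\gamma_j$. So there it annihilates $\Gamma_B$, and also $\varphi_\ell$ when $\ell(\gamma_j)=0$. The least values of $|\ell|^2/2$ on the nonzero vectors of $E_6^*,E_7^*,E_8^*$ are $\frac23,\frac34,1$, each at least $1-\kappa$. Hence $\Lambda^{-c/2}G(F^L)(d\delta_j)=O(|\delta_j|^{1-\kappa})$.

A real node has real branches, so its vanishing cycle changes sign under conjugation. The expression for the real marking is then single-valued in $\delta_j$, and the bound improves to $O(|\delta_j|)$.

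Now multiply a test form by cutoff functions which vanish for $|\delta_j|\le\varepsilon$. The derivative of the $j$th cutoff contributes $O(\varepsilon^{\kappa-1}\varepsilon)$ for a real node, and $O(\varepsilon^{2\kappa-2}\varepsilon^{1-\kappa}\varepsilon)$ for a conjugate pair. Both are $O(\varepsilon^\kappa)$.
\end{proof}

\section{The general case}

\begin{theorem}\label{good}
Every real point of $\mathcal A$ is good.
\end{theorem}

We assume that the set of points which are not good is nonempty, and will reach a contradiction. Over a Zariski open part of its Zariski closure the base is smooth, and the curves are equisingular and have a simultaneous normalization. Choose a point $f_0$ in this part which is not good. Let $S$ be the manifold of real points of the closure near $f_0$. Choose analytic semialgebraic coordinates $(f',n)$ with $S=\{n=0\}$, and put $r=|n|$. All nearby points off $S$ are good. It suffices to prove that
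\begin{equation}
\rho/r\text{ is integrable near }f_0. \label{goal}
\end{equation}
Indeed, by Lemma \ref{bdd} a cutoff at $r=\varepsilon$ produces an error $O(\int_{r\le2\varepsilon}\rho/r)$, so (\ref{goal}) implies that $f_0$ is good.

By Proposition \ref{nodal} the curves in $S$ have a singular point which is not a node. Call a singular point \emph{special} if it consists of two smooth branches, or of three smooth branches which are not all tangent. These are the types $A_{2j-1}$ $(j\ge1)$ and $D_{2j}$ $(j\ge2)$. There are two cases, according to whether all the singular points are special.

In both cases we use resolution of singularities. Near $f_0$ the set $\Omega$ is covered, up to measure zero, by finitely many analytic images of orthants in which $\rho$, $r$ and the Jacobian are monomials times units. So for a small neighborhood $U$ the integral $\int_U\rho r^s$ converges exactly for $s>s_0$ and has the order of $(s-s_0)^{-l}$ as $s\downarrow s_0$. The numbers $s_0$ and $l\ge1$ do not change when $U$ shrinks.

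\begin{lemma}\label{blow}
Suppose (\ref{goal}) fails. Then there are $f_1\in S$ and a probability measure $\nu$ on the limits of $(n/r,\Gamma_B,M)$ at $f_1$ with the following properties, for all real functionals $y_1,y_2$ on $V$ which vanish on $T_{f_1}S$.
\begin{enumerate}
\item[(a)] If the matrix $(\Gamma(y_i,y_j))$ is positive semidefinite $\nu$-almost everywhere, then it is singular almost everywhere.
\item[(b)] If $\Gamma(y_1,y_1)=0$ and $\Gamma(y_1,y_2)\ge0$ almost everywhere, then $\Gamma(y_1,y_2)=0$ almost everywhere.
\end{enumerate}
\end{lemma}

\begin{proof}
By hypothesis $\sigma=s_0+1\ge0$. Let $\eta=\sum\eta_i(n)\,dn_i$ have coefficients which are smooth for $n\ne0$ and homogeneous of degree $\sigma$. For $s>s_0$ and $\psi\in C_c^\infty(U)$ we may test (\ref{eq}) with $\psi r^{s-s_0}\eta$, since a cutoff at $r=\varepsilon$ costs $O(\int_{r\le2\varepsilon}\rho r^s)$. Normalize $\rho r^s\,df$ on $U$, take its image under $f\mapsto(f,n/r,\Gamma_B,M)$, and let $s\downarrow s_0$ along a subsequence. The limit lies over $S$ and has positive mass over the interior of $U$. Only the term $\psi\,\Gamma:\nabla\eta$ survives in the tested equation. Disintegrating over $S$, we obtain $f_1$ and $\nu$ such that
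\begin{equation}
\int\Gamma:\nabla\eta\ d\nu=0\quad\text{for all such }\eta. \label{lim}
\end{equation}

Regard $y_1,y_2$ as linear functions of $n$. First take $\eta=\varepsilon r^\sigma\chi(y_1/(\varepsilon r))\,dy_j$, where $\chi$ has compact support and $\chi'(0)=1$. Letting $\varepsilon\to0$ gives $\int_{y_1=0}\Gamma(y_1,y_j)\,d\nu=0$. This proves both assertions on the set $\{y_1=0\}$.

Next let $Q=y_1^2+y_2^2+\varepsilon^2r^2$. For (a) take $\eta=Q^{(\sigma-1)/2}(y_1dy_1+y_2dy_2)$, and for (b) take $\eta=Q^{(\sigma-1)/2}y_2\,dy_1$. The terms in which $r$ is differentiated are $O(\varepsilon^2|y|Q^{(\sigma-3)/2})$. They are bounded and tend to zero pointwise. In case (a) the other terms have sum at least $Q^{(\sigma-1)/2}$ times the least eigenvalue of the matrix. In case (b) their sum is at least $Q^{(\sigma-3)/2}y_1^2\,\Gamma(y_1,y_2)$. Fatou's lemma and (\ref{lim}) give both assertions on $\{y_1\neq0\}$.
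\end{proof}

\begin{proposition}\label{nonspecial}
If the curves in $S$ have a singular point which is not special, then (\ref{goal}) holds.
\end{proposition}

\begin{proof}
Suppose not, and take $f_1,\nu$ from Lemma \ref{blow}. Let $p_0=(z_0,t_0)$ be a singular point of $f_1$ which is not special, and write $t'=t-t_0$. Let $\phi$ be a meromorphic germ on the normalization at the preimages $p_i$ of $p_0$, and put $y_\phi(\psi)=\sum\Res_{p_i}\phi\psi\omega$. Call $\phi$ \emph{normal} if its poles are at most simple and
\[
\sum\Res_{p_i}\phi\,dt=\sum\Res_{p_i}\phi\,dz=0 .
\]
Then $y_\phi$ vanishes on $T_{f_1}S$. Indeed, differentiating the simultaneous normalization shows that a tangent vector $\psi$ satisfies $\psi\omega=\dot t\,dz-\dot z\,dt$, where $\dot z,\dot t$ are holomorphic and have the same values at all the $p_i$. Holomorphic germs are normal. If a branch is singular, a germ with a simple pole on that branch alone is normal. If all branches are smooth, the polar parts of the normal germs form a space of dimension at least two, since $p_0$ is not special.

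\emph{Suppose $p_0$ is not real}, say $\im t_0>0$. Call a normal germ \emph{null} if $\sum(\Res_{p_i}\phi\,dt)^2=0$. By the preceding remarks there is a null germ with a pole. Each limit $\Gamma$ defines a bidifferential $\mathcal B$. At regular points its only pole is the diagonal one, and it satisfies Corollary \ref{refl}. Put $\mathcal B_\phi(q)=\sum\Res_{p=p_i}\phi(p)\mathcal B(p,q)$. Interchanging two residues gives
\begin{equation}
\sum\Res\phi'\mathcal B_\phi-\sum\Res\phi\,\mathcal B_{\phi'}=\pm\sum\Res\phi\,d\phi'. \label{comm}
\end{equation}

We claim that $\mathcal B_\phi=0$ almost everywhere for each null $\phi$. This is clear for $t'^a\phi$ with $a$ large. By descending induction we may assume that $\mathcal B_{t'\phi}=\mathcal B_{t'^2\phi}=0$. Then $\Gamma(y_\phi)\,\omega=t'^2\mathcal B_\phi$. Equation (\ref{comm}) with $\phi'=t'^2\phi$ gives
\[
\Gamma(y_\phi,y_\phi)=\pm\sum(\Res_{p_i}\phi\,dt)^2=0 .
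\]
Taking residues at the conjugate points gives
\[
\Gamma(y_\phi,\bar y_\phi)=4(\im t_0)^2\,\mathcal K(\phi,\phi)\ge0,
\]
where $\mathcal K(\phi,\phi)$ is the value of the kernel $\mathcal K$ on the residue functional of $\phi$. So the matrix of $\Gamma$ on $\re y_\phi,\im y_\phi$ is a nonnegative multiple of the identity. By Lemma \ref{blow}(a), $\mathcal K(\phi,\phi)=0$ almost everywhere. By the Cauchy--Schwarz inequality $\mathcal B_\phi$ vanishes where $\im t<0$. Every component of the curve meets this set, so the claim follows.

Apply the claim to a null germ $\phi$ with a pole at $p_i$, and to the germ $\phi'$ which is a local parameter at $p_i$ and zero at the other preimages. This contradicts (\ref{comm}).

\emph{Suppose $p_0$ is real.} The branches are smooth and real, with local parameter $t'$. By Lemma \ref{herm} a limit $\Gamma_B$ is an average of forms $\Gamma_X$ with $X$ Hermitian and $\pi(X)=f_1$. The spectral projections $\Pi_i(t)$ of $X+tY$ are analytic at $t_0$ and mutually orthogonal, and $\Gamma_X\omega\omega=\tr(\Pi_i(t_p)\Pi_j(t_q))\,dt_p\,dt_q$ on the branches $i,j$. So for germs with at most simple poles
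\begin{equation}
\Gamma_B(y_\phi,y_{\phi'})=\sum_i(\Res_{p_i}\phi\,dt)(\Res_{p_i}\phi'dt). \label{gb}
\end{equation}

Next, if $\phi$ is real and holomorphic then
\begin{equation}
M(y_\phi,y_\phi)\le0,\quad\text{with equality only if }M(y_\phi,\cdot)=0. \label{neg}
\end{equation}
To see this, note that the form $\pi\|dh\|^2-M(y_h,y_h)$ stays positive semidefinite in the limit, for $h$ supported near regular real points. By the Cauchy--Schwarz inequality it suffices to write $y_\phi$ as a limit of functionals $y_h$ with $\|dh\|\to0$. Now $y_\phi(\psi)$ is a combination of the coefficients of $t'^{-l}$, $l\ge1$, in $\psi\omega/dt$ on the branches. Such a coefficient is the limit of $y_h$ for $h=\varepsilon^{l-1}\chi(t'/\varepsilon)$, where $\chi$ is supported near $1$ and has suitable moments. The energy is $O(\varepsilon^{2l-2})$. For $l=1$ we average over many values of $\varepsilon$ with disjoint supports.

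Let $\phi$ be a real normal germ and put $y_a=y_{t'^a\phi}$. We have
\[
\Gamma(y_a,y_e)=\Gamma_B(y_a,y_e)+M(y_{a+2},y_e)-2M(y_{a+1},y_{e+1})+M(y_a,y_{e+2}).
\]
Suppose $a\ge2$ and $M(y_e,\cdot)=0$ almost everywhere for $e>a$. Then $\Gamma(y_a,y_a)=0$ and $\Gamma(y_a,-y_{a-2})=-M(y_a,y_a)\ge0$. Lemma \ref{blow}(b) and (\ref{neg}) give $M(y_a,\cdot)=0$ almost everywhere. By descending induction this holds for all $a\ge2$. Now (\ref{gb}) and (\ref{neg}) give
\[
\Gamma(y_\phi,y_\phi)\ge\sum(\Res_{p_i}\phi\,dt)^2 .
\]
So $\Gamma$ is almost everywhere positive definite on a fixed two-dimensional space of such functionals. This contradicts Lemma \ref{blow}(a).
\end{proof}

The deformations of special points are hyperelliptic, which permits a direct estimate. The bookkeeping by clusters of roots is the usual one for degenerating hyperelliptic curves (compare \cite{CH}).

\begin{proposition}\label{special}
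If all singular points of the curves in $S$ are special, then (\ref{goal}) holds.
\end{proposition}

\begin{proof}
It is enough to check the exponent along each face $\{\varepsilon=0\}$ of the orthants. If $r$ does not vanish on the face, this follows from integrability off $S$. So suppose that the face maps into $S$, and work at a general point of it. Let $\mathsf v$ denote the order in $\varepsilon$. Let $\mathcal T$ be the module of vector fields tangent to the face. Each $\partial\in\mathcal T$ satisfies $\mathsf v(\partial H)\ge\mathsf v(H)$ for all meromorphic functions $H$. We regard $\mathcal T$ as a lattice in $V$ over the Laurent series in $\varepsilon$, by means of $\partial\mapsto\partial f$, and write $\mathsf a$ for the order of its determinant. We must show that
\begin{equation}
\mathsf a+\mathsf v(\rho)>\mathsf v(r). \label{val}
\end{equation}

Near a special point the family is induced from one of the versal families
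\begin{align*}
A_{2j-1}:&\quad w^2=p(u),\\
D_{2j}:&\quad uy^2+2ky=q(u),\quad\text{with }w=uy+k,\ \ w^2=p(u)=k^2+uq(u).
\end{align*}
In both cases $p$ is monic of degree $2j$ and $\omega$ is a unit times $du/w$. Also $D$ is a unit times the product of the discriminants of the $p$. The parameters of these families vanish on $S$. After replacing $\varepsilon$ by a root, the roots of each $p$ are analytic and of positive order.

A \emph{cluster} $\cs$ is a set of $m=m_\cs\ge2$ roots of one $p$, cut out by a disc for the valuation $\mathsf v$. Its depth $h_\cs$ is the least order of a difference of two of its roots. Its disc is $\{u:\mathsf v(u-e)\ge h_\cs\}$, where $e\in\cs$. Let $d_\cs>0$ be $h_\cs$ minus the depth of the next larger cluster, with $d_\cs=h_\cs$ for the full set of roots. On the disc of $\cs$ the generic order of $p$ is $o_\cs=\sum_{\mathfrak t\supseteq\cs}m_{\mathfrak t}d_{\mathfrak t}$. Summing over all clusters of all the $p$,
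\begin{equation}
\mathsf v(D)=\sum d_\cs\,m(m-1). \label{vd}
\end{equation}

We shall make two choices of interpolation nodes, with $i_\cs=\lfloor m/2\rfloor$ and with $i_\cs=\lfloor(m-1)/2\rfloor$. Each cluster owns some nodes, and $\cs$ together with its subclusters owns $i_\cs$ of them. A node $u$ owned by $\cs$ satisfies $\mathsf v(u-e)=h_\cs$ for all $e\in\cs$.

\emph{The order of $df$.} Take $i_\cs=\lfloor m/2\rfloor$. Suppose $\cs$ splits into $l$ maximal subclusters or single roots. The reduction of $p'/p$ shows that $l-1$ zeros of $p'$, counted with multiplicity, satisfy the condition on nodes, and $\cs$ needs at most $\lfloor l/2\rfloor$ nodes. We choose its nodes among these zeros. There is one exception: in type $D$, if the disc of $\cs$ contains $0$, we choose general points of the disc.

For $\partial\in\mathcal T$ and $e_0\in\cs$ the polynomial
\[
\partial p+(\partial e_0)\,p'=-\sum_e\partial(e-e_0)\,\frac{p}{u-e}
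\]
has order at least $o_\cs$ on the disc of $\cs$. In the exceptional case the same holds with $e_0$ replaced by $0$. So the divided difference of $\partial p$ at the first $a$ nodes owned by $\cs$ has order at least $o_\cs-(a-1)h_\cs$. Express these $j$ functionals in terms of the remainder of $\partial p$ modulo the polynomial whose roots are all the nodes. The determinant of this change is the product of the differences of nodes with different owners. Hence the lattice of remainders has determinant of order at least
\[
\sum d_\cs\Big(i_\cs m-\binom{i_\cs}2\Big).
\]
In type $D$ we use the functional $\partial k$, of order at least $\mathsf v(k)$, and on its kernel we use the remainder of $\partial q=\partial p/u$. Division by $u$ costs the sum of the orders of the nodes. A disc centered at $0$ contains at most half as many nodes as roots, so this sum is at most $\frac12\mathsf v(p(0))=\mathsf v(k)$. Thus the same bound holds.

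As $\varepsilon\to0$, the coefficients of the remainders and the functionals $\partial k$ tend to the conditions which define the adjoint ideals. At one singular point which is not a node, let $\zeta$ be the coefficient of $u^j$ in $p$ (type $A$) or in $q$ (type $D$). The functional $\partial\zeta$ is nonzero on the adjoint ideal and vanishes on its product with the maximal ideal. All these limit functionals are independent on $V$. This is because $H^1$ vanishes, on the normalization, for the canonical sheaf twisted by $\mathcal O(2)$, and for its subsheaf of sections vanishing at the preimages of that point. Therefore
\begin{equation}
\mathsf a\ge\mathsf v(\zeta)+\sum d_\cs\Big(im-\binom i2\Big),\qquad i=\lfloor m/2\rfloor. \label{va}
\end{equation}

\emph{The order of $\rho$.} Let $H$ be the Gram determinant of the monomial basis of $P$ for the $L^2$-norm of $\psi\omega$. In every marking $H$ is a constant times $|\Lambda|^2\det\im\tau$. By the nilpotent orbit theorem there is a marking in which $\im\tau$ is bounded below and is $O(|\log\varepsilon|)$. The theta series of all cosets of $L^g$ are bounded there. The transformation law gives
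\[
\rho=O\big(|D|^{\kappa-1}H^{-c/4}|\log\varepsilon|^{cg/4}\big).
\]

To bound $H$ below, take $i_\cs=\lfloor(m-1)/2\rfloor$, choose general nodes, and lift them to the curve. At a node owned by $\cs$ the mean value inequality gives $|\psi|\le C\varepsilon^{o_\cs/2-h_\cs}\|\psi\omega\|$.

The polynomial in $u$ which interpolates $w$ (type $A$) or $y$ (type $D$) at these $j-1$ points tends to zero. For $w$ and for $w/u$ this follows from Lagrange's formula, whose terms have order at least $\sum_{\mathfrak t\supseteq\cs}d_{\mathfrak t}(m_{\mathfrak t}/2-i_{\mathfrak t})>0$. For $k/u$ the interpolating polynomial is $k(1-\prod(1-u/u_l))/u$, and the orders of the nodes $u_l$ have sum less than $\mathsf v(k)$. So the lifted nodes converge to the subscheme with ideal $(w,u^{j-1})$ or $(y,u^{j-1})$. This ideal consists of the $\psi$ for which $\psi\omega$ has at most simple poles on the normalization. These subschemes impose independent conditions on $P$, since a differential on a compact Riemann surface may have arbitrary polar parts of order at least two.

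The exterior product of the evaluations at the nodes is therefore the product of the Vandermonde determinants of the nodes times a vector with nonzero limit. The $L^2$-norm also dominates a fixed norm on $P$. It follows that $H\ge C\varepsilon^{-2\lambda}$ with
\begin{equation}
\lambda=\sum d_\cs\Big(i\Big(\frac m2-1\Big)-\binom i2\Big),\qquad i=\lfloor(m-1)/2\rfloor, \label{vl}
\end{equation}
and so $\mathsf v(\rho)\ge(\kappa-1)\mathsf v(D)+(5-6\kappa)\lambda$.

Combining this with (\ref{vd}), (\ref{va}) and (\ref{vl}) gives $\mathsf a+\mathsf v(\rho)\ge\mathsf v(\zeta)+\sum d_\cs\,\mathsf e(m_\cs)$, where
\[
\mathsf e(m)=\begin{cases}\frac14\kappa\,m(m+2),& m\text{ even},\\[2pt] \frac14(m-1)\big(\kappa(m+3)-1\big),& m\text{ odd}.\end{cases}
\]
Since $\kappa\ge\frac16$, all the terms are nonnegative. The full set of roots has even size and gives a positive term. Finally $\zeta$ vanishes on $S$, so $\mathsf v(\zeta)\ge\mathsf v(r)$. This proves (\ref{val}).
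\end{proof}

Propositions \ref{nonspecial} and \ref{special} complete the proof of Theorem \ref{good}.

\section{The product formula}

Write $a=x(0)$ and order $b$ increasingly. Since $f=\pi(X)$ with $X$ real symmetric,
\begin{equation}
|x(t)-a|\le|t|\,|b|,\qquad |x(1)-b|\le|a|, \label{weyl}
\end{equation}
and $f\mapsto a$ is proper on $\overline\Omega$. By (\ref{wts}) the measure $\rho\,df$ is homogeneous of degree $N+\kappa N(N-1)$. This is also the degree of $\varpi=\prod_{i<j}|a_i-a_j|^{2\kappa}da$.

\begin{lemma}\label{cond}
The image of $\rho\,df$ under $f\mapsto a$ is a positive multiple of $\varpi$. For a symmetric polynomial $h$, the conditional mean $K_th(a)$ of $h(x(t))$ given $a$ is a symmetric polynomial, and $\Delta_\kappa K_t=K_t\Delta_\kappa$.
\end{lemma}

\begin{proof}
For a function $H$ on $\mathcal A$ let $\mathcal LH=\Gamma:\nabla dH-\kappa\,dH(f_{zz})$. The covector $dx_i(t)$ is $\psi\mapsto-(\psi/f_z)(x_i(t),t)$. So the form of the pole of $\mathcal B$ gives $\Gamma(dx_i(t),dx_j(t))=\delta_{ij}$. Also $\Delta_\kappa\prod(z-x_i)=-\kappa\,\partial_z^2\prod(z-x_i)$. Hence
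\[
\mathcal L\big(h(x(t))\big)=(\Delta_\kappa h)(x(t))
\]
for each smooth symmetric $h$. Such an $h$ is a smooth function of the elementary symmetric polynomials, by Glaeser's theorem.

Let $h_0$ be smooth and symmetric with compact support. By Theorem \ref{good} we may test (\ref{eq}) with $h_0(a)\,dh(x(t))-h(x(t))\,dh_0(a)$. The result is
\[
\int(\Delta_\kappa h_0)(a)\,h(x(t))\,\rho\,df=\int h_0(a)\,(\Delta_\kappa h)(x(t))\,\rho\,df .
\]
For a polynomial $h$, the symmetrized image of $h(x(t))\rho\,df$ is tempered, by homogeneity and (\ref{weyl}). It is annihilated by a power of the transpose of $\Delta_\kappa$. Its Dunkl transform is then supported at the origin, so it is a polynomial times $\varpi$. For $h=1$ this polynomial is homogeneous of degree zero. The last assertion now follows from the displayed equation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By homogeneity and (\ref{weyl}), $K_t=\sum_{n\ge0}t^nK^{(n)}$ for $t>0$, where $K^{(n)}$ lowers degrees by $n$ and commutes with $\Delta_\kappa$. The iterated commutator of $K_t$ with multiplications by $h_1,\dots,h_l$ inserts the factor $\prod(h_i(x(t))-h_i(a))=O(t^l)$ in the conditional mean. So $K^{(n)}$ is a differential operator of order at most $n$ on the algebra of symmetric polynomials, and hence on the open chamber.

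We now use an argument due to Berezin. The principal symbol $s(a,\xi)$ of an operator commuting with $\Delta_\kappa$ satisfies $\xi\cdot\partial_as=0$. It is a Killing tensor of Euclidean space, so it is polynomial in $a$. If the operator is nonzero, has order $l\le n$ and lowers degrees by $n$, then $s$ is homogeneous of degree $l-n$ in $a$. Thus $l=n$ and $s$ does not depend on $a$. Let $s_n(\xi)$ be the symbol of order $n$ of $K^{(n)}$. It is symmetric, because the $n$-fold commutator of $K^{(n)}$ with $|a|^2/2$ is $n!\,s_n(a)$. The operator $K^{(n)}-s_n(T)$ has order less than $n$, so it vanishes. Hence $K_1=\sum s_n(T)$.

By (\ref{weyl}), $(K_1h)(0)=h(b)=(J_\kappa(b,T)h)(0)$ for all $h$. Therefore $\sum s_n(y)=J_\kappa(b,y)$. Let $\mu_{a,b}$ be the conditional law of $x(1)$ given $a$. It is a probability measure because $\rho>0$ on $\Omega$, and it has the stated compact support. Apply $K_1$ to the homogeneous components of $J_\kappa(\cdot,y)$ and sum. This gives (\ref{prod}) for almost all $a$. Weak limits of these measures give it for all $a$, and for $b$ with repeated coordinates.
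\end{proof}

\section{Concluding remarks}

In the language of \cite{GM}, we have shown that $a\boxplus_\beta b$ is a genuine random spectrum for $\beta=\frac23,\frac12,\frac13$ and every $N$. The construction gives somewhat more. For almost all $a$ and for $b$ with distinct coordinates, scaling shows that the roots $x(t)$ of one random hyperbolic polynomial have the law $\mu_{a,tb}$ for every $t>0$.

Three properties of the even lattice $L$ were used: the second and fourth moments of its roots are those of a sphere, the nonzero vectors of $L^*$ have squared length at least $2(1-\kappa)$, and $\kappa\ge\frac16$. The lattices $A_1,A_2,D_4$ have them too. Together with $E_6,E_7,E_8$ they are the simply laced members of Deligne's exceptional series \cite{De}. The identity $\mathcal E_c=0$ holds for every $c$, but the construction also needs a solution of (\ref{heat}), and here that is supplied by a lattice. So the method says nothing about general $\kappa$, nor about Stanley's conjecture.

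\begin{thebibliography}{99}

\bibitem{Am} B. Amri, Note on Bessel functions of type $A_{N-1}$, arXiv:1304.5016.

\bibitem{B1} A. Beauville, Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes, Lecture Notes in Math. 1194, Springer, 1986, 8--18.

\bibitem{B2} A. Beauville, Jacobiennes des courbes spectrales et syst\`emes hamiltoniens compl\`etement int\'egrables, Acta Math. 164 (1990), 211--235.

\bibitem{B3} A. Beauville, Determinantal hypersurfaces, Michigan Math. J. 48 (2000), 39--64.

\bibitem{BBO} P. Biane, P. Bougerol and N. O'Connell, Continuous crystals and Duistermaat--Heckman measure for Coxeter groups, arXiv:0804.2356.

\bibitem{CH} M. Cornalba and J. Harris, Divisor classes associated to families of stable varieties, with applications to the moduli space of curves, Ann. Sci. \'Ecole Norm. Sup. 21 (1988), 455--475.

\bibitem{De} P. Deligne, La s\'erie exceptionnelle de groupes de Lie, C. R. Acad. Sci. Paris 322 (1996), 321--326.

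\bibitem{F} J. Fay, \emph{Theta Functions on Riemann Surfaces}, Lecture Notes in Math. 352, Springer, 1973.

\bibitem{GM} V. Gorin and A. W. Marcus, Crystallization of random matrix orbits, arXiv:1706.07393.

\bibitem{HV} J. W. Helton and V. Vinnikov, Linear matrix inequality representation of sets, Comm. Pure Appl. Math. 60 (2007), 654--674.

\bibitem{KZ} M. Kaneko and D. Zagier, Supersingular $j$-invariants, hypergeometric series, and Atkin's orthogonal polynomials, \emph{Computational Perspectives on Number Theory}, Amer. Math. Soc., 1998, 97--126.

\bibitem{Ma} Yu. I. Manin, Functional equations for quantum theta functions, arXiv:math/0307393.

\bibitem{MMS} S. Mathur, S. Mukhi and A. Sen, On the classification of rational conformal field theories, Phys. Lett. B 213 (1988), 303--308.

\bibitem{Me} P. Mergny, Stability of the Markov--Krein transform under classical convolutions, arXiv:2610.18436.

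\bibitem{PSV} D. Plaumann, B. Sturmfels and C. Vinzant, Computing linear matrix representations of Helton--Vinnikov curves, arXiv:1011.6057.

\bibitem{R} M. R\"osler, A positive radial product formula for the Dunkl kernel, Trans. Amer. Math. Soc. 355 (2003), 2413--2438.

\bibitem{RV} M. R\"osler and M. Voit, Dunkl theory, convolution algebras, and related Markov processes, arXiv:2609.26394.

\bibitem{Sp} D. Speyer, Horn's problem, Vinnikov curves, and the hive cone, Duke Math. J. 127 (2005), 395--427.

\bibitem{St} R. P. Stanley, Some combinatorial properties of Jack symmetric functions, Adv. Math. 77 (1989), 76--115.

\end{thebibliography}
\end{document}
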